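\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\def\E{\mathbb E}
\def\HH{\mathcal H}
\def\K{\mathcal K}
\def\SA{\mathcal S}
\def\U{\mathcal U}
\def\T{\mathsf T}
\def\one{\mathbf 1}
\def\eps{\varepsilon}

\begin{document}
\title{On the theta point of a polymer on the hierarchical lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjectured tricritical phase diagram for a random walk with three-body repulsion and two-body attraction on the hierarchical lattice of dimension $2<d<4$. For every strength of the repulsion, a single theta point divides the phase boundary into a first-order part and a second-order part. On the second-order part the susceptibility exponent exists and exceeds one. In three dimensions, for weak repulsion, it equals one at the theta point. The proof is not perturbative. It uses a Lojasiewicz inequality for an action whose gradient descent is the renormalization group, together with a count of sign changes.
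\end{abstract}

\section{Introduction}
The aim of this paper is to establish the phase diagram below.

\begin{thm}\label{main}
Let $b\ge2$ be an integer, $2<d<4$ and $L=b^{1/d}$. Let $X$ be the random walk on the $d$-dimensional hierarchical lattice, in which the ball $B_N$ of radius $L^N$ has $b^N$ points (see Section 2). Let $\ell_T(x)$ be the time spent at $x$ up to time $T$. Fix $u>0$, put $V(t)=ut^3+gt^2+\nu t$, and set
\[
\chi_N(g,\nu)=\int_0^\infty \E_0\Big[e^{-\sum_xV(\ell_T(x))};\ X[0,T]\subset B_N\Big]\,dT .
\]
Then the susceptibility $\chi=\lim\chi_N$ and the pressure $p=\lim b^{-N}\log\chi_N$ exist. There are a convex function $\nu_c=\nu_c(g)$ on $\mathbb R$ and a number $g_\theta<0$ with the following properties, where $\eps\downarrow0$ and $c=c(g)>0$.
\begin{enumerate}
\item If $\nu>\nu_c$, then $\chi<\infty$ and $p=0$. If $\nu<\nu_c$, then $\chi=\infty$ and $p>0$.
\item For $g<g_\theta$ the transition is of first order:
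\[
\chi(g,\nu_c)<\infty,\qquad p(g,\nu_c-\eps)\ge c\eps .
\]
\item For $g\ge g_\theta$ the transition is continuous: $L^{-2N}\chi_N(g,\nu_c)$ has a finite positive limit, and
\[
\chi(g,\nu_c+\eps)=\eps^{-\gamma(g)+o(1)},\qquad p(g,\nu_c-\eps)=O(\eps^{1+c}).
\]
\item We have $1<\gamma(g)<\frac2{d-2}$ for all $g>g_\theta$, and also for $g=g_\theta$ if $d<3$. If $d\ge3$ and $u$ is small enough, then $\gamma(g_\theta)=1$.
\item At $(g,\nu_c(g))$ the renormalization group trajectory converges to a fixed point $w^g$. For $g\geq g_\theta$ it is Gaussian exactly when $\gamma(g)=1$. For every $u$, the fixed point $w^{g_\theta}$ differs from all the $w^g$ with $g\ge0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The mean length of the polymer per site is $-b^{-N}\partial_\nu\log\chi_N$. By convexity it tends to the density $-\partial_\nu p$ wherever $p$ is differentiable. So the density jumps across the phase boundary if $g<g_\theta$, and vanishes continuously if $g\ge g_\theta$.
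\end{rmk}

De Gennes \cite{dG} identified the theta point of a polymer, where attraction and repulsion balance, as a tricritical point. Bauerschmidt, Lohmann and Slade \cite{BLS} formulated the above phase diagram as a conjecture for the same interaction on $\mathbb Z^3$. For small $u$ they constructed a point $(g,\nu)$ with Gaussian behaviour. They left open whether lines of first- and second-order transitions meet there, whether it is the only Gaussian point, and whether the susceptibility diverges there with exponent one. Their method does not reach the dense phase. Bauerschmidt and Slade \cite{BS} obtained the phase diagram on the complete graph, with numerical input for the cubic potential. Collapse has also been analysed for partially directed walks (see \cite{PD} for three dimensions) and, through finite-dimensional recursions, on some fractals \cite{DV}.

The hierarchical walk is that of Brydges, Evans and Imbrie \cite{BEI}. They treated weak repulsion in $d=4$, as did Brydges--Imbrie \cite{BI} and, in the dense phase, Golowich--Imbrie \cite{GI}. For hierarchical spin systems, non-Gaussian fixed points were constructed near $d=4$ by Bleher--Sinai \cite{BlS}, in $d=3$ by Koch--Wittwer \cite{KW}, and for a continuous version of the recursion by Felder \cite{Fe}. The weakly coupled $\varphi^6_3$ model was studied in \cite{MS}. Theorem \ref{main} answers the hierarchical versions of the three questions from \cite{BLS}, the third at the level of the exponent. Apart from the assertion $\gamma(g_\theta)=1$, it needs no small parameter, and $L$ need not be large.

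Here is an outline of the proof. The model is governed by a recursion $w\mapsto Rw$ on functions of one variable. In a suitable Hilbert space, $R$ is gradient descent with unit step for an action $\SA$. Such monotone quantities are familiar for continuous flows in the local potential approximation \cite{Zu,GHM}. We prove a Lojasiewicz inequality \cite{Lo} for $\SA$ by Simon's reduction to finite dimensions \cite{Si}. As in \cite{AMA}, it follows that bounded trajectories converge, with no information needed on the nondegeneracy of the fixed points.

To identify the limits we use that $R$ does not increase the number of sign changes of a difference. This plays the role of the zero number for scalar parabolic equations \cite{Ma,CLM}. On the phase boundary every function of the trajectory exceeds $1$ somewhere. If this bump escapes to infinity, the transition is of first order. Otherwise it is continuous. Two trajectories with different $g$ cross at most once, and this forces a single threshold between the two cases.

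Section 2 derives the recursion and its elementary properties. Section 3 contains the Lojasiewicz inequality (Lemma \ref{loj}) and the convergence lemma (Lemma \ref{conv}). Theorem \ref{main} is deduced in Section 4.

\section{Preliminaries}
The hierarchical lattice is the group of finitely supported sequences $(x_1,x_2,\dots)$ in $\mathbb Z/b\mathbb Z$. We put $|x|=L^n$ if $x_n$ is the last nonzero entry, and $|0|=0$. Let $Q_j$ be the operator of averaging over the cosets of $B_j=\{|x|\le L^j\}$. The walk $X$ has generator $-\sum_{j\ge0}L^{-2j}(Q_j-Q_{j+1})$, so its jump rates are a constant times $|x-y|^{-d-2}$. Set
\[
r=L^{2-d},\qquad \sigma=1-r,\qquad \beta=r/\sigma,\qquad \kappa=\frac{L^2-1}{\sigma b}\in(0,\beta).
\]
Then $br=L^2$ and $br^2>1$, while $br^3\le1$ if and only if $d\ge3$. The positive constants $c,C$ may change from line to line.

For $\tau>0$ define a Markov kernel on $[0,\infty)$ by
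\begin{equation}\label{kernel}
K_\tau f(s)=e^{-s/\tau}\sum_{k\ge0}a_k\frac{(s/\tau)^k}{k!},\qquad a_0=f(0),\quad a_k=\int_0^\infty f(\tau t)\frac{t^{k-1}e^{-t}}{(k-1)!}\,dt .
\end{equation}
It maps $e^{-\lambda s}$ to $e^{-\lambda s/(1+\tau\lambda)}$. The law $K_\tau(s,\cdot)$ has mean $s$ and variance $2\tau s$, and is asymptotically normal as $s\to\infty$. Its density on $(0,\infty)$ is
\begin{equation}\label{density}
t^{-1}e^{-(s+t)/\tau}I(st/\tau^2),\qquad I(x)=\sum_{k\ge1}\frac{x^k}{k!\,(k-1)!}.
\end{equation}
Note that $I(x)/I(Ax)\to0$ as $x\to\infty$, for every $A>1$. The renormalization group map and the trajectory of the model are
\[
Pf(s)=K_\sigma f(rs),\qquad Rw=P(w^b),\qquad w_0(s)=K_1(e^{-V})(\kappa s),\qquad w_n=R^nw_0 .
\]
There are two explicit fixed points: the \emph{Gaussian} one, $w=1$, and $\omega(s)=e^{-\kappa s}$. We have $w_n(0)=1$, $w_n\ge\omega$, and $w_n(s)\to0$ as $s\to\infty$. By H\"older's inequality, $\log w_n(s)$ is convex in $(g,\nu)$.

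Identities like the next one are usually derived by supersymmetry \cite{BEI,BS}. We give a direct proof.

\begin{lem}\label{rep}
With $\vartheta=(1-1/b)/\sigma>1$ and a constant $C_0=C_0(b,d)>0$, we have for $N\ge1$
\[
\chi_N=C_0L^{2N}\int_0^\infty\big(w_{N-1}^b-\omega^b\big)e^{-\vartheta s}\,ds .
\]
\end{lem}

\begin{proof}
On $B_N$ the operator $Q_j$, $j\ge N$, restricts to $b^{N-j}Q_N$. So the walk killed on leaving $B_N$ has Green matrix
\[
G=\sum_{j<N}L^{2j}(Q_j-Q_{j+1})+\Gamma Q_N,\qquad \Gamma=L^{2N}\,\frac{1-L^{-2}/b}{1-1/b}.
\]
Put $\tau_0=1$, $\tau_j=(1-L^{-2})r^j=\sigma\kappa r^{j-1}$ for $j\ge1$, and $\tau=\tau_N/(1-1/b)$. Summation by parts gives $G=G'+\tau\one\one^t$, where $G'_{xy}=\sum_{j<N}\tau_j1_{x-y\in B_j}$.

Give $B_N$ the value $t$. For $j=N-1,\dots,0$, give each coset of $B_j$ a conditionally independent value with law $K_{\tau_j}(t',\cdot)$, where $t'$ is the value of the coset of $B_{j+1}$ containing it. For a bounded Borel function $F$ on $[0,\infty)^{B_N}$, let $Z^F(t)$ be the expectation of $F$ evaluated at the values of the points. Let
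\[
J(F)=b^{-N}\sum_{x\in B_N}\int_0^\infty\E_x\big[F(\ell_T);\ X[0,T]\subset B_N\big]dT .
\]
Take $F=\exp(-\sum\lambda_xt_x)$, and regard $\lambda>0$ as a diagonal matrix. The quantity $\one^tA^{-1}\one$ is additive under direct sums of matrices $A$. It changes from $y$ to $y/(1+\tau_jy)$ when $\tau_j\one\one^t$ is added to $A$. Hence $Z^F(t)=e^{-\Lambda t}$ with $\Lambda=\one^t(\lambda^{-1}+G')^{-1}\one$. By the Feynman--Kac formula and $G\one=\Gamma\one$,
\[
J(F)=b^{-N}\one^t(G^{-1}+\lambda)^{-1}\one=\Gamma-\frac{\Gamma^2}{b^N}\one^t(\lambda^{-1}+G)^{-1}\one=\Gamma-\frac{\Gamma^2}{b^N}\frac\Lambda{1+\tau\Lambda}.
\]
Equivalently,
\[
J(F)=\Big(\Gamma-\frac{\Gamma^2}{b^N\tau}\Big)F(0)+\frac{\Gamma^2}{b^N\tau^2}\int_0^\infty Z^F(t)e^{-t/\tau}dt .
\]
Finite signed measures are determined by their Laplace transforms, so this holds for all $F$. For $F=\prod_xe^{-V(t_x)}-1_{\{0\}}$ we have $J(F)=\chi_N$ and $F(0)=0$. Since $\tau_j=\sigma\kappa r^{j-1}$, scaling gives $Z^F(\kappa r^{N-1}s)=w_{N-1}(s)^b-\omega(s)^b$. The lemma follows.
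\end{proof}

\begin{lem}\label{pressure}
The pressure exists. There is $M=M(b,d)\ge1$ such that, with $M_n=\sup w_n$,
\[
b^{-n}\log(M_n/M)\le p\le b^{-n}\log M_n\qquad(n\ge0).
\]
In particular $p\ge0$, and $p=0$ if and only if $M_n\le M$ for all $n$.
\end{lem}

\begin{proof}
For $w=w_n$, the function $e^{\beta s}w(s)$ has nonnegative Taylor coefficients. So it is increasing, and its logarithm is convex in $\log s$. The latter gives
\[
\log\frac{w(t)}{w(s)}\ge\frac{sw'(s)}{w(s)}\log\frac ts-\beta\Big(t-s-s\log\frac ts\Big).
\]
Thus, for $s\ge1$, we have $w\ge c\,w(s)$ on one of the intervals $[s-\frac12\sqrt s,s]$ and $[s,s+\frac12\sqrt s]$. Both have $K_\sigma(s,\cdot)$-probability bounded below. Therefore
\begin{equation}\label{bump}
w_{n+1}(s/r)\ge c\,w_n(s)^b\qquad(s\ge1),
\end{equation}
with $c=c(b,d)$. As $w\le e^\beta w(1)$ on $[0,1]$, we get $M^{1-b}M_n^b\le M_{n+1}\le M_n^b$ for some $M$. So $b^{-n}\log M_n$ decreases, and $b^{-n}\log(M_n/M)$ increases, to a common limit $p'\ge0$.

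Lemma \ref{rep} gives $\limsup b^{-N}\log\chi_N\le p'$. This suffices if $p'=0$, because $\chi_N\ge\chi_1>0$. If $p'>0$, take $n$ large and $s\ge1$ with $w_n(s)\ge cM_n$. By (\ref{bump}), $w_{n+j}\ge(cM_n)^{b^j}$ on $[sr^{-j},sr^{-j}+1]$. Since $r^{-j}=o(b^j)$, Lemma \ref{rep} yields $\liminf b^{-N}\log\chi_N\ge b^{-n}\log(cM_n)$. Now let $n\to\infty$.
\end{proof}

The \emph{pattern} of a continuous function on $(0,\infty)$ is the alternating word formed by its successive strict signs. We say that a function has \emph{type} $({-}{+}{-})$ if its pattern is a subword of $({-}{+}{-})$, and similarly for other words. Types are preserved under pointwise limits.

\begin{lem}\label{signs}
Let $\tau\le1$. Let $f\not\equiv0$ be continuous, with $f(0)=0$, $|f|\le Ce^{s/2}$, and $k<\infty$ sign changes. Then $K_\tau f$ has at most $k$ zeros in $(0,\infty)$, counted with multiplicity, and its pattern is a final segment of the pattern of $f$. If both patterns are $({+}{-})$, then $(K_\tau f)'(0)>0$.
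\end{lem}

\begin{proof}
We use two classical forms of Descartes' rule \cite[Part V, Chapter 1]{PS}. The moment sequence of a function on $(0,\infty)$ has no more sign changes than the function. An entire series has no more positive zeros, with multiplicity, than its coefficients have sign changes. Applied to (\ref{kernel}), these give the bound. The last sign of $f$ is the sign of $a_j$ for large $j$, hence of $K_\tau f(s)$ for large $s$. This gives the statement on patterns.

Suppose $f(\tau t)$ changes from $+$ to $-$ at $t_0$ only. Then $(j-1)!\,a_j\le t_0^{j-1}a_1$. So $a_1\le0$ would imply $K_\tau f\le0$.
\end{proof}

The functions $w^b-\tilde w^b$ and $w-\tilde w$ have the same sign for positive $w,\tilde w$. Inspecting $V$, we obtain for all $n$:
\begin{gather}
w_n-1\ \text{ has type }({-}{+}{-}),\text{ and type }({+}{-})\text{ if }g\ge0;\label{type1}\\
w_n(g,\nu)-w_n(g',\nu')\ \text{ has type }({+}{-})\text{ if }g>g'.\label{type2}
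\end{gather}

Let $d\mu=s^{-1}e^{-s}ds$, and let $\HH$ be the Hilbert space of functions
\[
f(s)=e^{-\beta s}\sum_{k\ge1}a_k\frac{(\beta s)^k}{k!},\qquad \|f\|^2=\sum_{k\ge1}\frac{r^ka_k^2}k<\infty .
\]
Convergence in $\HH$ implies $C^1$ convergence on compact sets. By Cauchy--Schwarz,
\begin{equation}\label{point}
|f(s)|\le C\|f\|\,se^{\rho s},\qquad \rho=\frac{\sqrt r}{1+\sqrt r}<\frac12 .
\end{equation}
If $f(0)=0$ and $|f|\le Ce^{s/2}$, the coefficients of $Pf$ are at most $C(2/(1+r))^k$ in absolute value. So $Pf$ lies in a compact subset of $\HH$ depending only on $C$, and termwise integration gives
\begin{equation}\label{dual}
\langle Pf,\phi\rangle=\int f\phi\,d\mu\qquad(\phi\in\HH).
\end{equation}
On such functions $P$ also turns bounded pointwise convergence into norm convergence. For bounded $m$, the operator $\T_mf=P(mf)$ is therefore compact and self-adjoint on $\HH$, with quadratic form $\int mf^2d\mu$. By (\ref{point}),
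\begin{equation}\label{mult}
\|\T_m\|\le C\int|m|e^{-cs}ds;\qquad\text{hence }\ \|\T_m\|\le C\|f\|^c\ \text{ if }\ |m|\le C\min(1,|f|).
\end{equation}
These operators enter through the identity
\begin{equation}\label{diff}
Rw-R\tilde w=\T_m(w-\tilde w),\qquad m=\sum_{i=0}^{b-1}w^i\tilde w^{\,b-1-i}.
\end{equation}

If $m>0$, the matrix of $\T_m$ in the coordinates $a_k$ has positive entries. By the Perron--Frobenius theorem its top eigenvalue is simple and has a positive eigenfunction. We write $\lambda(w)$ for this eigenvalue when $m=bw^{b-1}$. The eigenfunction $s\omega$ shows that $\lambda(\omega)=L^{-2}$.

At $w=1$ the operator is $bP$. It is triangular on the polynomials vanishing at $0$, which are dense in $\HH$ by (\ref{point}) and (\ref{dual}). So its eigenvalues are $br^j$, $j\ge1$, and $\lambda(1)=L^2$. The unit eigenfunctions $q_j$ are $\mu$-orthogonal polynomials of degree $j$. We take $q_3$ to be a positive multiple of $-s(s^2-6s+6)$. Its pattern is $({-}{+}{-})$, and
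\begin{equation}\label{cubic}
\int q_3^3\,d\mu<0,\qquad\text{since}\quad\int_0^\infty s^2(s^2-6s+6)^3e^{-s}ds=3168 .
\end{equation}

Finally, let $\mathcal A$ be the set of continuous $w$ such that $w(0)=1$, $w-1$ has type $({-}{+}{-})$, and $\omega\le R^nw\le M$ for all $n\ge0$. Let $\K$ be the closure of $R\mathcal A$ in $1+\HH$. It is a compact subset of $\mathcal A$, and $R:\K\to\K$ is Lipschitz. If $p=0$, then $w_n\in\K$ for $n\ge1$. The proof of the next lemma is postponed to Section 3.

\begin{lem}\label{fixed}
Let $w\in\K$ be a fixed point of $R$ other than $1$. Then $w(s)\to0$ as $s\to\infty$. If also $w\ne\omega$, then $w>\omega$ on $(0,\infty)$ and
\[
1/r<\lambda(w)<L^2 .
\]
Moreover, in that case either $w-1$ has pattern $({-}{+}{-})$, or it has pattern $({+}{-})$ and $w'(0)>0$.
\end{lem}

\section{A convergence lemma for the renormalization group}
For bounded $w\in1+\HH$ define the action
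\[
\SA(w)=\frac12\|w-1\|^2-\int\Big(\frac{w^{b+1}-1}{b+1}-(w-1)\Big)d\mu .
\]
By (\ref{dual}), its derivative in a bounded direction $\phi\in\HH$ is $\langle w-Rw,\phi\rangle$. By (\ref{diff}), this gradient is Lipschitz on uniformly bounded sets of functions. In particular $\SA$ is continuous on $\K$. The integral is convex in $w\ge0$, which gives
\begin{equation}\label{descent}
\SA(w)-\SA(Rw)\ge\tfrac12\|w-Rw\|^2\qquad(w\in\K).
\end{equation}
The following inequality is proved at the end of this section.

\begin{lem}\label{loj}
Let $w_*\in\K$ be a fixed point other than $1$. There are $C>0$ and $\alpha\in[\frac12,1)$ such that all $w\in\K$ near $w_*$ satisfy
\[
|\SA(w)-\SA(w_*)|^\alpha\le C\|w-Rw\| .
\]
\end{lem}

\begin{lem}\label{conv}
For every $w\in\K$, the sequence $R^nw$ converges to a fixed point. There is a ball $\U$ about $\omega$ in $\K$ such that $R\U\subset\U$ and $\|R^nw-\omega\|\le CL^{-2n}$ for $w\in\U$. In particular the basin of $\omega$ is open in $\K$.
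\end{lem}

\begin{proof}
Put $v_n=R^nw$. By (\ref{descent}), $\|v_{n+1}-v_n\|\to0$, so every limit point is fixed. If $1$ is the only limit point, we are done by compactness. Otherwise let $w_*\ne1$ be a limit point. Then $y_n=\SA(v_n)-\SA(w_*)$ decreases to $0$. If some $y_n$ vanishes, the sequence is eventually constant. If not, then whenever $v_n$ lies in the neighbourhood of Lemma \ref{loj},
\[
y_n^{1-\alpha}-y_{n+1}^{1-\alpha}\ge(1-\alpha)y_n^{-\alpha}(y_n-y_{n+1})\ge c\|v_{n+1}-v_n\| .
\]
Start at a large $n$ for which $v_n$ is very close to $w_*$. The length of the trajectory up to its exit from the neighbourhood is at most $Cy_n^{1-\alpha}$. So it never exits, has finite length, and converges.

By (\ref{mult}) and (\ref{diff}), $\|Rw-\omega\|\le(L^{-2}+C\|w-\omega\|^c)\|w-\omega\|$ on $\K$. In a small ball this first gives geometric decay. The error terms are then summable, which gives the stated rate.
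\end{proof}

We also need to know how fast two trajectories separate. Let $m$ be positive, bounded and continuous. Suppose that either $k=0$, or $m\equiv b$ and $k\le2$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\T_m$, and let $E$ be the span of the first $k+1$ eigenfunctions. Then $\lambda_{k+1}>\lambda_{k+2}$, and elements of $E$ have at most $k$ sign changes. Write $f=f^++f^-$ with $f^+\in E$ and $f^-\perp E$. If $\|\T-\T_m\|\le\delta$, then
\begin{equation}\label{cone}
\|(\T f)^+\|\ge\lambda_{k+1}\|f^+\|-\delta\|f\|,\qquad \|(\T f)^-\|\le\lambda_{k+2}\|f^-\|+\delta\|f\| .
\end{equation}
Fix $A\ge1$ and a small $\eta>0$, and put $\mathcal C_A=\{\|f^-\|\le A\|f^+\|\}$. For small $\delta$, the operator $\T$ then has three properties:
\begin{itemize}
\item it preserves $\mathcal C_A$;
\item on $\mathcal C_A$ it multiplies $\|f^+\|$ by at least $\lambda_{k+1}-\eta$;
\item outside $\mathcal C_A$ it multiplies $\|f^-\|$ by at most $\lambda_{k+2}+\eta$.
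\end{itemize}

\begin{lem}\label{growth}
Take $A=1$ and $\delta$ as above. Let $m_1,\dots,m_n$, $n\geq1$, be positive, bounded and continuous, with $\|\T_{m_j}-\T_m\|\le\delta$. Let $f\not\equiv0$ be bounded and continuous, with $f(0)=0$ and exactly $k$ sign changes. Then
\[
\|\T_{m_n}\cdots\T_{m_1}Pf\|\ge c(f)(\lambda_{k+1}-\eta)^n,\qquad c(f)=\inf_{\phi\in\mathcal C_1,\ \|\phi\|=1}\int|f\phi|\,d\mu>0 .
\]
\end{lem}

\begin{proof}
Since $\dim E<\infty$, any sequence of unit vectors in $\mathcal C_1$ has a subsequence converging weakly, hence pointwise, to a nonzero analytic function. So $c(f)>0$ by Fatou's lemma.

The space $\T_{m_1}\cdots\T_{m_n}E$ lies in $\mathcal C_1$ and has dimension $k+1$. It contains a unit vector $\phi=\T_{m_1}\cdots\T_{m_n}q$ which vanishes at $k$ points separating the signs of $f$. By Lemma \ref{signs} these zeros are simple and there are no others. So we may assume $f\phi\ge0$. Then
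\[
c(f)\le\langle Pf,\phi\rangle=\langle\T_{m_n}\cdots\T_{m_1}Pf,q\rangle,\qquad \|q\|\le(\lambda_{k+1}-\eta)^{-n}.\qedhere
\]
\end{proof}

\begin{lem}\label{compare}
Let $w,\tilde w\in\K$.
\begin{enumerate}
\item[(a)] If $\tilde w\le w$ and $\tilde w\ne w$, then $R^n\tilde w\to\omega$.
\item[(b)] If $w-\tilde w\ne0$ has at most one sign change, then $R^nw$ and $R^n\tilde w$ do not both tend to $1$.
\item[(c)] If $w\ne1$ and $h_n=R^nw-1\to0$, then $d\ge3$, $\liminf\|h_n\|^{1/n}\ge br^3$, and $h_n/\|h_n\|\to q_3$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{signs} the differences in question never vanish identically and gain no sign changes. By Lemma \ref{conv} and (\ref{mult}), the operators in (\ref{diff}) converge in norm. So Lemma \ref{growth} applies from a large time on.

(a) Suppose the limit $\tilde w_*$ is not $\omega$. The limiting multiplier is at least $b\tilde w_*^{b-1}$, so its top eigenvalue is at least $\lambda(\tilde w_*)>1$. Then the difference grows exponentially, which is impossible in $\K$.

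(b) The difference would grow at least like $(br^2-\eta)^n$, and $br^2>1$.

(c) As $h_n$ has at most two sign changes, $\liminf\|h_n\|^{1/n}\ge br^3$. Hence $br^3\le1$. Use the splitting with $k=1$. For each $A$, we have $h_n\notin\mathcal C_A$ for large $n$, since otherwise $h_n$ would grow. So the components along $q_1,q_2$ are $o(\|h_n\|)$.

Now use $k=2$. The sequence cannot remain outside $\mathcal C_1$, since it would be $O((br^4+\eta)^n)$. So it eventually stays inside. There (\ref{cone}) shows that $y_n=\|h_n^-\|/\|h_n^+\|$ satisfies $y_{n+1}\le ry_n+o(1)$. Thus $h_n/\|h_n\|$ approaches $\{\pm q_3\}$, and the type of $h_n$ fixes the sign.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{fixed}.}
By Lemma \ref{signs}, $w-1=P(w^b-1)$ has a strict sign on some interval $[A,\infty)$. Put $\phi=|w-1|$. On this interval $|w^b-1|=\Phi(\phi)$, where $\Phi(x)=(1+x)^b-1$ or $\Phi(x)=1-(1-x)^b$ according to the sign. By (\ref{density}), for large $s$ the contribution of $(0,A]$ to $P(w^b-1)(s)$ is smaller in absolute value than that of $[A+1,A+2]$. So, if $S$ has law $P(s,\cdot)$,
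\[
\phi(s)\ge\E\big[\Phi(\phi(S));\ S\ge A+2\big],
\]
and $S/s\to r$ in probability as $s\to\infty$. Let $a=\liminf_{s\to\infty}\phi(s)$. If $a=0$, there are arbitrarily large $s$ at which $\phi(s)$ is small and equals $\min_{[A+2,s]}\phi$. At these points $\phi(s)\ge(1-o(1))\Phi(\phi(s))$, contrary to $\Phi'(0)=b$. So $a>0$ and $a\ge\Phi(a)$. This forces the second form of $\Phi$, and $a=1$. That is, $w\to0$.

Suppose the pattern of $w-1$ is $(-)$. Then $\phi$ and $\phi_0=1-\omega\ge\phi$ both solve $\phi=P\Phi(\phi)$. By (\ref{dual}), $\int(\Phi(\phi)\phi_0-\Phi(\phi_0)\phi)\,d\mu=0$. As $\Phi(x)/x$ is strictly decreasing, $w=\omega$. With Lemma \ref{signs} this proves the claims about patterns.

Let $w\ne\omega$ and $\lambda=\lambda(w)$. Then $w-\omega=P(w^b-\omega^b)>0$ on $(0,\infty)$. By (\ref{diff}) it is fixed by an operator whose multiplier is at most $m=bw^{b-1}$. So $\lambda\ge1$. The operators $D_-=s\partial^2$, $D_0=s\partial(\partial-1)$ and $D_+=s(\partial-1)^2$ satisfy
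\[
D_-P=rPD_-,\qquad D_0P=PD_0,\qquad rD_+P=PD_+ .
\]
This is immediate on exponentials. It extends by approximation to bounded functions with two bounded continuous derivatives, such as $w^b$. With $y=b(b-1)sw^{b-2}(w')^2$ we have
\[
D_-w^b=mD_-w+y,\quad D_0w^b=mD_0w+y,\quad D_+w^b=mD_+w+y-(1-\tfrac1b)msw .
\]
Let $\psi>0$ satisfy $\T_m\psi=\lambda\psi$. Put $x_i=\int m(D_iw)\psi\,d\mu$ and $Y=\int y\psi\,d\mu>0$. Also put $z=x_+-2x_0+x_-=\int msw\psi\,d\mu>0$. Apply each $D_i$ to $w=P(w^b)$ and integrate against $m\psi\,d\mu$. By (\ref{dual}),
\[
x_-=r\lambda(x_-+Y),\qquad x_0=\lambda(x_0+Y),\qquad rx_+=\lambda\big(x_++Y-(1-\tfrac1b)z\big).
\]
Eliminating the $x_i$ gives
\[
(br-\lambda)(\lambda-1)(r\lambda-1)\,z=b\sigma^2\lambda(1+\lambda)\,Y>0 .
\]
Since $\lambda\ge1$ and $br>1/r$, we conclude that $1/r<\lambda<br=L^2$. \hfill$\square$

\medskip\noindent\textbf{Proof of Lemma \ref{loj}.}
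The action is only defined on bounded functions. So we construct the finite-dimensional reduction in the Banach space $\mathcal X$ of bounded continuous functions vanishing at $0$, and make the estimates in $\HH$. Let $m=bw_*^{b-1}$ and $\T=\T_m$. Let $W$ be the finite-dimensional kernel of $1-\T$ in $\HH$, and $\Pi$ the orthogonal projection onto it. By Lemma \ref{fixed}, $m\to0$ at infinity.

We first show that $W\subset\mathcal X$. Write $m=m'+m''$, where $m'$ has compact support and $0\le m''\le\frac12$. If $f\in W$, then $f=P(m'f)+P(m''f)$, and the first term is bounded. Iteration gives $|f|\le C+2^{-j}P^j|f|$ for all $j$. Since $|f|\le Ce^{s/2}$ and $Pe^{s/2}\le e^{s/2}$, the function $f$ is bounded.

For $\phi\in W$ we have $\langle f,\phi\rangle=\int fm\phi\,d\mu$, so $\Pi$ extends boundedly to $\mathcal X$. The operator $\T$ is compact on $\mathcal X$, because $|(\T f)'|\le C\|f\|_\infty$ and $|\T f|\le\|f\|_\infty Pm$, where $Pm\to0$ at infinity. Now $1-\T+\Pi$ is invertible on $\HH$, and its kernel in $\mathcal X$ lies in $\HH$. So it is also invertible on $\mathcal X$. By the analytic inverse function theorem, the polynomial map
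\[
\Psi(w)=w-Rw+\Pi(w-w_*)
\]
from $1+\mathcal X$ to $\mathcal X$ has an analytic local inverse at $w_*$. For small $\xi\in W$ put $w_\xi=\Psi^{-1}(\xi)$. The equation $w_\xi=Rw_\xi-\Pi(w_\xi-w_*)+\xi$ shows that $\xi\mapsto w_\xi$ is analytic into $1+\HH$ as well. So $F(\xi)=\SA(w_\xi)$ is real analytic. Lojasiewicz's inequality \cite{Lo} gives
\[
|F(\xi)-F(0)|^\alpha\le C|\nabla F(\xi)|
\]
near $0$, for some $\alpha\in[\frac12,1)$.

Let $w\in\K$ be close to $w_*$, and put $\xi=\Pi(w-w_*)$. By (\ref{diff}),
\[
w-Rw=\Psi(w)-\Psi(w_\xi)=(1-\T_{\tilde m}+\Pi)(w-w_\xi).
\]
Although $w$ need not be uniformly close to $w_*$, it is bounded by $M$. So $\|\T_{\tilde m}-\T\|$ is small by (\ref{mult}). Hence $\|w-w_\xi\|\le C\|w-Rw\|$. As the gradient of $\SA$ is Lipschitz,
\[
|\SA(w)-F(\xi)|\le C\|w-Rw\|^2,\qquad |\nabla F(\xi)|\le C\|w_\xi-Rw_\xi\|\le C\|w-Rw\| .
\]
Since $2\alpha\ge1$, the lemma follows. \hfill$\square$

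\section{Proof of the main theorem}
The pressure is finite, convex, and nonincreasing in $\nu$. By Lemma \ref{pressure} it vanishes when $V\ge0$, and it is positive when $\nu$ is so negative that $M_0>M$. So $\{p=0\}=\{\nu\ge\nu_c(g)\}$ for a finite convex, hence continuous, function $\nu_c$. On this set Lemma \ref{rep} and (\ref{point}) give
\begin{equation}\label{chibound}
\chi_N\le CL^{2N}\|w_{N-1}-\omega\|\qquad(N\ge2).
\end{equation}
By Lemma \ref{conv}, $\chi<\infty$ whenever $w_n\to\omega$. By Lemma \ref{compare}(a) this is the case for $\nu>\nu_c$. This proves part 1.

From now on $w_n=w_n^g$ is the trajectory at $(g,\nu_c(g))$, and $w^g$ is its limit. Put
\[
\mathcal F=\{g:\ w^g=\omega\}.
\]
This set is open. It contains all sufficiently negative $g$, by the first part of the next lemma.

\begin{lem}\label{limits}
Let $(u_i,g_i,\nu_i)$ be parameters with $p=0$, $g_i\le0$ and $u_i$ bounded. Let $w_1^{(i)}$ be the corresponding elements of $\K$. If $|g_i|+|\nu_i|\to\infty$, then $w_1^{(i)}\to\omega$. If $(u_i,g_i,\nu_i)\to(0,g,\nu)$, then $g=0$, $\nu\ge0$, and $w_1^{(i)}$ tends to the function $w_1$ of the potential $\nu t$.
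\end{lem}

\begin{proof}
It suffices to find the pointwise limit of $w_0^{(i)}\le M$. By (\ref{density}) and the bound $w_0^{(i)}(2s)\le M$, the contribution of $t>A$ to $w_0^{(i)}(s)$ tends to $0$ as $A\to\infty$, uniformly in $i$.

In the first case, Fatou's lemma shows that no subsequence of $V_i$ tends to $-\infty$ on an interval. So the direction of $(g_i,\nu_i)$ tends to $(0,1)$. On $(0,A]$ we then have $V_i\ge0$ for large $i$, and $V_i\to\infty$ pointwise. Only the atom at $0$ survives, and it contributes $\omega$.

In the second case, Fatou's lemma gives $K_1(e^{-gt^2-\nu t})\le M$. So $g=0$ and $\nu\ge0$, and we conclude by dominated convergence on $[0,A]$.
\end{proof}

\noindent\textbf{The theta point.}
We claim that $\sup w_n^g>1$ for all $g$ and $n$. Suppose $w_n\le1$. Then $w_{n+1}<1$ on $(0,\infty)$, $w_{n+1}'(0)<0$, and $w_{n+1}\to0$ at infinity. Both $w_{n+1}$ and $w_{n+1}'$ depend continuously on $\nu$ in the supremum norm. So $w_{n+1}\le1$, and hence $p=0$, for some $\nu<\nu_c$. This is a contradiction.

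Let $g\in\mathcal F$. Since $w_n\to\omega$ locally in $C^1$, there are points
\begin{equation}\label{escape}
s_n\to\infty\quad\text{with}\quad w_n(s_n)>1 .
\end{equation}
So $w_n-1$ has pattern $({-}{+}{-})$ for large $n$, and then for all $n$ by Lemma \ref{signs}. Hence $w_n'(0)\le0$ for all $n$, and $g<0$ by (\ref{type1}).

Let $g\notin\mathcal F$. By Lemmas \ref{fixed} and \ref{compare}(c), $(w_n-1)/\|w_n-1\|$ converges to a function whose pattern contains $({+}{-})$. A function of type $({-}{+}{-})$ cannot become positive again after these two signs. So there are $A,c_1>0$ such that, for large $n$ and every $\tilde w\in1+\HH$ with $\tilde w-1$ of type $({-}{+}{-})$,
\begin{equation}\label{nobump}
\|\tilde w-w_n\|\le c_1\|w_n-1\|\quad\Longrightarrow\quad \tilde w\le1\text{ on }[A,\infty)\ \text{ and }\ \sup\tilde w\le2M .
\end{equation}

Suppose now that $g'<g$, $g\in\mathcal F$ and $g'\notin\mathcal F$. For large $n$, the function $w_n^g-w_n^{g'}$ is negative at $s=1$, because $w^{g'}>\omega$. It is positive at $s_n$ by (\ref{escape}) and (\ref{nobump}). This contradicts (\ref{type2}). Therefore $\mathcal F=(-\infty,g_\theta)$ for some $g_\theta\le0$. Letting $g\uparrow g_\theta$ we get
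\begin{equation}\label{slope}
(w_n^{g_\theta})'(0)\le0\quad\text{for all }n .
\end{equation}

If $g\ge0$, then $w^g\ne1$ by (\ref{type1}) and Lemma \ref{compare}(b). So $(w^g)'(0)>0$ by Lemma \ref{fixed}. Thus $w^g\ne w^{g_\theta}$, and in particular $g_\theta<0$.

Moreover, $w^g\ne1$ for every $g>g_\theta$. Otherwise $w^{g_\theta}-1$ would have type $({-}{+})$ by (\ref{type2}). Lemma \ref{fixed} would then give $w^{g_\theta}=1$, contrary to Lemma \ref{compare}(b). If $d<3$, then also $w^{g_\theta}\ne1$, by Lemma \ref{compare}(c).

\medskip\noindent\textbf{The first-order line.}
Let $g<g_\theta$. We already know that $\chi(g,\nu_c)<\infty$. For large $N$ consider the Markov chain $S_N,S_{N-1},\dots,S_0$ defined as follows. It starts from the point $S_N=s_N$ of (\ref{escape}). Given $S_{n+1}=s$, the law of $S_n$ is
\[
w_n(t)^b\,P(s,dt)/w_{n+1}(s).
\]
Then $\E\,w_n(S_n)^{-b}=\E\,w_{n+1}(S_{n+1})^{-1}$. By Jensen's inequality and downward induction,
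\begin{equation}\label{inverse}
\E\,w_n(S_n)^{-1}\le1\qquad(n\le N).
\end{equation}
Also $\int|\sqrt t-\sqrt{rs}|\,P(s,dt)\le\sqrt{2\sigma}$, by the formula for the variance. With $w_n\le M$ and (\ref{inverse}), this gives $\E|\sqrt{S_n}-\sqrt{rS_{n+1}}|\le M^b\sqrt{2\sigma}$. Summing a geometric series, we find
\[
\E\big|\sqrt{S_n}-y_n\big|\le C_1,\qquad y_n=\sqrt{r^{N-n}s_N},
\]
with $C_1$ independent of $n$ and $N$.

Since $w_n\to\omega$, we can choose $Y\ge2C_1+1$, and then $n_0$, such that $w_n(s)<\frac12$ whenever $n\ge n_0$ and $Y-2C_1\le\sqrt s\le Y/\sqrt r+2C_1$. Suppose $y_n\in[Y,Y/\sqrt r]$ for some $n\in[n_0,N]$. Then $w_n(S_n)<\frac12$ with probability at least $\frac12$, contrary to (\ref{inverse}). As $y_N>Y$ for large $N$, it follows that $y_{n_0}>Y$. So $S_{n_0}\ge1$ with probability at least $\frac12$. Since $w_{n_0}\to0$ at infinity, (\ref{inverse}) now provides $A'$, independent of $N$, such that $S_{n_0}\in[1,A']$ with probability at least $\frac14$.

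Let $\zeta_n=-\partial_\nu\log w_n\ge0$. This function is continuous and positive on $(0,\infty)$. Differentiating the recursion gives
\[
\zeta_N(s_N)=b^{N-n_0}\,\E\,\zeta_{n_0}(S_{n_0})\ge cb^N .
\]
By convexity in $\nu$, we have $\log M_N\ge c\eps b^N$ at $\nu=\nu_c-\eps$. So $p\ge c\eps$, which proves part 2.

\medskip\noindent\textbf{The second-order line.}
Let $g\ge g_\theta$. By Lemma \ref{rep},
\[
L^{-2N}\chi_N(g,\nu_c)\to C_0\int_0^\infty\big((w^g)^b-\omega^b\big)e^{-\vartheta s}ds>0 .
\]
Put $\lambda=\lambda(w^g)\in(1/r,L^2]$ and fix a small $\eta>0$. Let $\tilde w_n$ be the trajectory at $\nu_c\pm\eps$, and let $e_n=\|\tilde w_n-w_n\|$. By (\ref{mult}) we can choose $n_0$ large and $\delta_0$ small with the following property. If $n\ge n_0$, $e_n\le\delta_0$ and $\sup\tilde w_n\le2M$, then the operator in (\ref{diff}) has norm at most $\lambda+\eta$, and it satisfies the hypothesis of Lemma \ref{growth} with $k=0$ and $m=b(w^g)^{b-1}$. Note that $e_{n_0}\le C\eps$.

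First take $\nu=\nu_c+\eps$. Let $n_\eps$ be the first $n\ge n_0$ with $e_n>\delta_0$. It is finite because $\tilde w_n\to\omega\ne w^g$, and it tends to infinity as $\eps\to0$. The function $f_\eps=w_{n_0}^b-\tilde w_{n_0}^b\ge0$ is concave in $\eps$, so $f_\eps\ge\eps f_1$ for $\eps\le1$. By Lemma \ref{growth},
\[
c\eps(\lambda-\eta)^{n_\eps}\le e_{n_\eps}\le C\eps(\lambda+\eta)^{n_\eps},\qquad \delta_0<e_{n_\eps}\le C .
\]
As $\tilde w_{n_\eps-1}$ is close to $w^g$, Lemma \ref{rep} gives $\chi\ge\chi_{n_\eps}\ge cL^{2n_\eps}$.

Every limit point of $\tilde w_{n_\eps}$ as $\eps\to0$ lies below $w^g$ and differs from it. By Lemma \ref{compare}(a) it is in the basin of $\omega$. By compactness there is $j$ with $\tilde w_{n_\eps+j}\in\U$ for all small $\eps$. Then Lemma \ref{conv} and (\ref{chibound}) give $\chi\le CL^{2n_\eps}$. Since $\eta$ was arbitrary,
\[
\chi(g,\nu_c+\eps)=\eps^{-\gamma(g)+o(1)},\qquad \gamma(g)=\frac{\log L^2}{\log\lambda(w^g)} .
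\]
Thus $\gamma(g)=1$ if $w^g=1$. Otherwise $1<\gamma(g)<2/(d-2)$ by Lemma \ref{fixed}.

Next take $\nu=\nu_c-\eps$. Let $n$ be the first index with $\sup\tilde w_n>2M$. It is finite because $p>0$, and it tends to infinity as $\eps\to0$. Suppose $\eps(\lambda+\eta)^n\le c\|w_n-1\|$ with $c$ small. Induction then gives $e_j\le C\eps(\lambda+\eta)^j\le\delta_0$ for $n_0\le j\le n$. So $e_n\le c_1\|w_n-1\|$, which contradicts (\ref{nobump}). Hence
\[
\eps\ge c(\lambda+\eta)^{-n}\|w_n-1\| .
\]
If $w^g\ne1$, then $\|w_n-1\|\ge c$ and $\lambda<b$. If $w^g=1$, then $\|w_n-1\|\ge c(br^3-\eta)^n$ by Lemma \ref{compare}(c), and $\lambda/(br^3)=r^{-2}<b$. In both cases $\eps\ge cb_1^{-n}$ for some $b_1\in(1,b)$. By Lemma \ref{pressure},
\[
p\le b^{1-n}\log(2M)=O(\eps^{1+c}).
\]
This proves parts 3 and 5, and all of part 4 except its last sentence.

\medskip\noindent\textbf{The Gaussian theta point.}
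Let $d\ge3$. It remains to show that $w^{g_\theta}=1$ for small $u$. The set $\K$ does not depend on $u$. Let $\Theta\subset\K$ be the closure of the set of all $w_n^{g_\theta}$ with $n\ge1$ and $u>0$. It is compact and $R$-invariant, and it does not meet the basin of $\omega$. By (\ref{slope}), its elements satisfy $w'(0)\le0$.

For the potential $\nu t$ with $\nu>0$, the trajectory consists of exponentials and tends to $\omega$. So Lemma \ref{limits} leaves only one possibility as $u\to0$: we have $(g_\theta,\nu_c(g_\theta))\to0$ and $w_1^{g_\theta}\to1$. It is therefore enough to show that $1$ attracts a neighbourhood of itself in $\Theta$.

For $w\in\Theta$ write
\[
h=w-1=h'+aq_3+h'',\qquad h'\in\operatorname{span}(q_1,q_2),\quad h''\perp q_1,q_2,q_3 .
\]
We claim that $\|h'\|=o(\|h\|)$ as $w\to1$ in $\Theta$. Suppose not, and use the splitting (\ref{cone}) with $m\equiv b$ and $k=1$. Then, for some $A$, there are elements of $\Theta$ tending to $1$ with $0\ne h\in\mathcal C_A$. Their trajectories stay in the cone and grow until they leave a fixed small ball, and the exit times tend to infinity.

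Shift the exit times to $0$ and pass to a subsequence. We obtain a trajectory $1+\bar h_n\in\Theta$, $n\le0$, with $\bar h_0\ne0$. It lies in the cone, and in the small ball for $n<0$. By (\ref{diff}) we can write $\bar h_0=U_j\bar h_{-j}$, where $U_j$ is a product of $j$ operators $\T_m$ close to $bP$, with $m>0$.

The map $\phi\mapsto(U_j\phi)^+$ is a bijection of $E$. Choose $\phi_j\in E$ with $(U_j\phi_j)^+=\bar h_0^+$. Both $\phi_j$ and $\bar h_{-j}$ have norm at most $C(br^2-\eta)^{-j}$. The final image of $\bar h_{-j}-\phi_j$ has no component in $E$, so none of its successive images is a nonzero element of $\mathcal C_A$. Therefore
\[
\|\bar h_0-U_j\phi_j\|\le C\Big(\frac{br^3+\eta}{br^2-\eta}\Big)^j\to0 .
\]
By Lemma \ref{signs}, $U_j\phi_j$ has at most one sign change. So the same is true of $\bar h_0$, and of $w_*-1$, where $w_*=\lim R^n(1+\bar h_0)\in\Theta$. Since $w_*\ne\omega$ and $w_*'(0)\le0$, Lemma \ref{fixed} gives $w_*=1$. This contradicts Lemma \ref{compare}(b), and the claim follows.

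Fix a large constant $A$ and put $\mathcal N(w)=\max(|a|,A\|h''\|)$. By the claim, $\mathcal N$ is comparable to $\|h\|$ near $1$ in $\Theta$. We have
\[
Rw-1=bPh+P\Phi(h),\qquad \Phi(h)=(1+h)^b-1-bh,
\]
and $\|P\Phi(h)\|=o(\|h\|)$ by (\ref{mult}). We check that $\mathcal N(Rw)<\mathcal N(w)$ for $w\ne1$ near $1$ in $\Theta$. If $d>3$, this holds because $br^3<1$.

If $d=3$, then $br^3=1$ and $br^4<1$. So we only need to estimate the new coefficient of $q_3$, and only when $|a|>\mathcal N(w)/2$. In that case $\|h/a-q_3\|\le3/A$, and the type of $h$ forces $a>0$. By (\ref{dual}) the new coefficient is $a+\int\Phi(h)q_3\,d\mu$. By (\ref{point}), $|\Phi(h)|\le Ch^2\le Ca^2s^2e^{2\rho s}$. Dominated convergence shows that $a^{-2}\int\Phi(h)q_3\,d\mu$ is close to $\binom b2\int q_3^3\,d\mu$ when $A$ is large and $h$ is small. This number is negative by (\ref{cubic}). So the new coefficient lies in $(0,a)$, as required.

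Consequently a trajectory in $\Theta$ which starts near $1$ stays near $1$. Its limit is a fixed point, at which $\mathcal N$ cannot decrease, so the limit is $1$. This completes the proof of Theorem \ref{main}. \hfill$\square$

\begin{rmk}
Two questions about this model are not settled here. We do not show that $w^g$, and hence $\gamma(g)$, is independent of $g>g_\theta$. For $3\le d<4$ and large $u$, we show only that $w^{g_\theta}$ is either Gaussian or a fixed point with pattern $({-}{+}{-})$. The conjecture on $\mathbb Z^3$ remains open, since our argument uses the hierarchical structure to reduce the renormalization group to functions of one variable.
\end{rmk}

\end{document}
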